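\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[textwidth=16cm,textheight=22cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Oa}{\mathcal{O}}
\newcommand{\Sa}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\RW}{\operatorname{RW}}
\newcommand{\la}{\langle}
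\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
\textbf{\LARGE Rozansky--Witten invariants and Chern classes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We show that the algebra of trivalent graphs modulo the AS and IHX relations is generated by closed polywheels, which answers a question of Nieper-Wi\ss kirchen. As a consequence, every Rozansky--Witten invariant of an irreducible compact hyperk\"ahler manifold is given by a universal formula in the intersection numbers of its Chern classes with a single class of degree two. In particular, these invariants only depend on the underlying topological manifold. \par
As a second application, we show that an additive rational finite type invariant of integral homology spheres is determined by its values on Seifert fibred homology spheres.
\end{abstract}

\tableofcontents

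\section{Introduction}

In this paper we express all Rozansky--Witten invariants of irreducible compact hyperk\"ahler manifolds through characteristic classes. \par
Rozansky and Witten \cite{RW} attach a number $b_\Gamma(X)$ to a compact hyperk\"ahler manifold $X$ of complex dimension $2n$ and a trivalent graph $\Gamma$ with $2n$ vertices. One places the curvature tensor at every vertex, contracts along the edges and integrates over $X$. Kapranov \cite{Ka} showed that the curvature may be replaced by the Atiyah class. The result only depends on the class of $\Gamma$ in \emph{graph homology}, the algebra $\Aa$ of trivalent graphs modulo the AS and IHX relations. \par
Chern numbers are examples of such invariants. They belong to the \emph{polywheels}, which are obtained from a disjoint union of wheels by summing over all ways of joining the spokes in pairs \cite{HS,Sa}. For a general graph the definition involves the Atiyah class itself and not just the traces of its powers. This raises the question of how much more than the Chern classes the numbers $b_\Gamma(X)$ can see. Sawon \cite{Sa} found a graph with eight vertices whose invariant is not a linear combination of Chern numbers. He also showed that for irreducible $X$ and $n\leq 5$ all invariants are rational functions of the Chern numbers, and left open whether the invariants of larger graphs are related to characteristic classes at all. Nieper-Wi\ss kirchen \cite[Section 3.5]{NW} introduced the subalgebra of $\Aa$ generated by the polywheels, on which the invariants can be computed from Chern classes, and asked whether it is a proper subalgebra. We show that it is not.

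\subparagraph{Summary of results and outline.}
Section \ref{Sec:Setup} fixes our conventions and states the results from the literature on Vogel's algebra $\Lambda$ which we need. Our main result, Theorem \ref{Thm:main}, is the following:
\begin{quote}
\emph{Every connected trivalent graph is, modulo AS and IHX, a rational linear combination of connected polywheels. Hence the polywheels generate the algebra $\Aa$.}
\end{quote}
The proof has two parts. In Section \ref{Sec:Cutting} we cut a connected diagram open at one of its legs and rewrite what remains as a tree with horizontal chords attached, see Theorem \ref{Thm:cut}. We deduce in Theorem \ref{Thm:Lambda} that $\Lambda$ is generated by Vogel's elements $t,x_3,x_4,\dots$. Together with relations found by Kneissler \cite{Kn}, this bounds the space of connected graphs modulo $t$ from above. In Section \ref{Sec:Polywheels} we show that the polywheels attain this bound. To that end we compute their values under the character of $\Lambda$ associated to the Lie superalgebra $D(2,1;\alpha)$. The ordinary weight of every closed graph vanishes for this superalgebra. Using its invariant integral we nevertheless obtain the character as a Gaussian integral over the even part, see Proposition \ref{Prop:Gauss}. \par
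Section \ref{Sec:Applications} contains the applications:
\begin{itemize}
\item For an irreducible compact hyperk\"ahler manifold $X$, every $b_\Gamma(X)$ is a universal rational function of the numbers
$$
\int_X \ch_{2m_1}(X)\cdots \ch_{2m_r}(X)\,\alpha^{2n-2(m_1+\dots+m_r)} \ \ ,
$$
where $\alpha\in H^2(X,\Q)$ is any class with $\alpha^{2n}\neq 0$. In particular, $b_\Gamma(X)$ is a homeomorphism invariant (Theorem \ref{Thm:RW} and Corollary \ref{Cor:top}).
\item The logarithms of the LMO invariants of Seifert fibred homology spheres span the space of connected graphs up to any given degree (Theorem \ref{Thm:Seifert}).
\end{itemize}

\subparagraph{Relation to earlier work.}
The algebra $\Lambda$, its character for $D(2,1;\alpha)$ and the calculus of chords on diagrams with four legs are due to Vogel \cite{Vo}; the last step of Section \ref{Sec:Cutting} is a variant of that calculus. The generation statement for $\Lambda$ is recorded as a conjecture in \cite{Kn}, where it is reported to hold up to degree $12$. We need it in all degrees and give a complete proof. The invariant integral of a Lie superalgebra is well known, see \cite{Go,SZ}. \par
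Our formula for $b_\Gamma(X)$ involves Chern monomials of all degrees. We do not decide whether the Chern numbers alone, that is the monomials of top degree, determine $b_\Gamma(X)$ when $n\geq 6$.

\section{Setup}\label{Sec:Setup}

In this section we collect the background on diagrams and on $D(2,1;\alpha)$. All spaces of diagrams are taken over $\Q$.

\subsection{Review of Jacobi diagrams}

A \emph{diagram} is a finite graph with univalent vertices, called \emph{legs}, and cyclically oriented trivalent vertices. We work modulo the AS and IHX relations \cite{BN}. Let $F_\ell(n)$ be the space of connected diagrams with $n$ labelled legs and first Betti number $\ell$, and put $F(n)=\bigoplus_\ell F_\ell(n)$. We write $\pi_{ij}$ for the transposition of the legs $i$ and $j$, and $F_\ell(n)^{\sgn}$ for the subspace on which all $\pi_{ij}$ act by $-1$. Graph homology $\Aa$ is the symmetric algebra on $F(0)$. The \emph{degree} of a trivalent graph is half its number of vertices. \par
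We use the usual Lie algebra notation, in which a diagram is written as a multilinear form $D(a_1,\dots,a_n)$. The diagram with one trivalent vertex is $f(a,b,c)=\la [a,b],c\ra$, and a letter $e$ occurring twice stands for an edge. The IHX relation implies the \emph{invariance relation}
\begin{equation}\label{Eq:inv}
\sum_{j=1}^n D(a_1,\dots,[b,a_j],\dots,a_n)=0 \ \ .
\end{equation}
We will precompose diagrams with the bracket, the cobracket and the chord,
$$
\mu(a\otimes b)=[a,b] \ , \qquad \delta(a)=e\otimes[a,e] \ , \qquad \Omega(a\otimes b)=[e,a]\otimes[e,b] \ \ .
$$
Thus $D\Omega_{ij}$ arises from $D$ by adding an edge between the legs $i$ and $j$. If the legs of $D$ are labelled $0,1,\dots,n$, then $D\delta_i$ arises by joining the legs $0$ and $i$ in a new vertex, whose third edge is the new leg $i$. Both operations raise $\ell$ by one, whereas precomposition with $\mu$ preserves $\ell$. The chord $\Omega_{ij}=\Omega_{ji}$ commutes with $\pi_{ij}$, and AS and IHX give
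\begin{align}
\delta\mu&=(1-\pi_{12})\,\Omega_{12} \ \ , \label{Eq:R1}\\
\Omega\,(\mu\otimes 1)&=(\mu\otimes 1)(\Omega_{13}+\Omega_{23}) \ , \qquad (\delta\otimes 1)\,\Omega=(\Omega_{13}+\Omega_{23})(\delta\otimes 1) \ \ , \label{Eq:R2}\\
[\Omega_{jk},\Omega_{kl}]&=[\Omega_{jl},\Omega_{jk}] \qquad \text{for distinct } j,k,l \ \ . \label{Eq:R3}
\end{align}
Operators acting on disjoint sets of legs commute.

\subsection{Vogel's algebra}\label{Sec:Vogel}

We recall the following facts from \cite{Vo}. An element of $\Lambda=F(3)^{\sgn}$ can be inserted at a trivalent vertex of a connected diagram, and the result does not depend on the vertex. This makes $\Lambda$ a commutative algebra with unit $f$, graded by $\ell$, which acts on $F(n)$ for $n=0$ and $n\geq 3$. The triangle is denoted by $t\in\Lambda_1$. Inserting a bubble, that is a cycle of length two, into an edge next to a trivalent vertex amounts to multiplication by $\pm 2t$. Removing a vertex from the prism over an $(\ell+1)$-gon gives an element $x_\ell\in\Lambda_\ell$, whose sign will not matter to us; one has $x_2=t^2$. Finally, $F(1)=0$, so that trivalent graphs with a bridge vanish. \par
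Let $\Lambda'\subset\Lambda$ be the subalgebra generated by $t$ and the $x_\ell$. Kneissler \cite{Kn} proved that $\Lambda'$ is spanned by the monomials $t^i x_{2m+1}^{j}x_{2m+3}^{k}$ with $m\geq 1$ and $i,j,k\geq 0$. He also showed that the distinct non-constant monomials of this form with $i=0$ are in degree preserving bijection with the monomials $u^av^b$, $b\geq 1$, where $u$ and $v$ have degrees $2$ and $3$. We only need the resulting bound.

\begin{theorem}[\cite{Kn}]\label{Thm:Kneissler}
For $\ell\geq 1$, the dimension of $(\Lambda'/t\Lambda')_\ell$ is at most the number of pairs of integers $a,j\geq 0$ with $2a+3j=\ell-3$.
\end{theorem}

\subsection{Polywheels}

The \emph{wheel} $w_{2m}$ is a cycle with $2m$ vertices, each carrying an unlabelled leg. Products of wheels are disjoint unions.

\begin{definition}
Let $w=w_{2m_1}\cdots w_{2m_r}$ and $|w|=m_1+\dots+m_r$. The \emph{polywheel} $\la w\ra\in\Aa$ is the sum of the graphs obtained by gluing the legs of $w$ in pairs in all possible ways. The \emph{connected polywheel} $\la w\ra_c\in F(0)$ is the sum of the connected terms. Both have degree $|w|$.
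\end{definition}

Sorting the pairings by their connected components shows that polywheels and connected polywheels generate the same subalgebra of $\Aa$. The graph $\Theta$ with two vertices and three edges is $\pm\la w_2\ra_c$. For $w\neq 1$, a connected pairing of $w_2w$ is a connected pairing of $w$ with a bubble inserted, in one of two ways, into one of the $|w|$ new edges. Hence
\begin{equation}\label{Eq:w2}
\la w_2w\ra_c=\pm 4|w|\,t\,\la w\ra_c \ \ .
\end{equation}

\subsection{The Lie superalgebra $D(2,1;\alpha)$}\label{Sec:D21}

Let $s=(s_1,s_2,s_3)\in\C^3$ satisfy $s_1+s_2+s_3=0$, and put
$$
\sigma=s_1s_2+s_1s_3+s_2s_3 \ , \qquad \tau=s_1s_2s_3 \ \ .
$$
We always assume $\sigma\tau\neq 0$. The corresponding member $\g$ of the family $D(2,1;\alpha)$ is a simple Lie superalgebra with $\g_0=\mathfrak{sl}_2^{\oplus 3}$ and $\g_1=\C^2\otimes\C^2\otimes\C^2$. There are coordinates $\epsilon_1,\epsilon_2,\epsilon_3$ on a Cartan subalgebra $\h$ in which the even roots are $\pm2\epsilon_i$ and the odd roots are $\pm\epsilon_1\pm\epsilon_2\pm\epsilon_3$. We identify $\g$ with $\g^*$ using the invariant form with $(\epsilon_i,\epsilon_j)=s_i\delta_{ij}$. The odd roots are isotropic. \par
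A diagram with $n$ labelled legs has a \emph{weight} in $(\g^{\otimes n})^{\g}$, and we denote the weight of $f$ again by $f$. By \cite{Vo}, see also \cite[Section 4]{Kn}, there is a character $\chi_s\colon\Lambda\to\C$ such that $\lambda\in\Lambda$ has weight $\chi_s(\lambda)f$. It satisfies
\begin{equation}\label{Eq:chi}
\chi_s(t)=0 \ , \qquad \chi_s(x_3)\neq 0 \ \ ,
\end{equation}
the second value being a non-zero constant times $\tau$. The Killing form of $\g$ vanishes, so $\Theta$ has weight zero. \par
The weight of a diagram with unlabelled legs is an invariant element of the algebra $\Oa=\operatorname{Sym}(\g^*)$ of polynomial functions. The wheel $w_{2m}$ has weight $W_m(z)=\operatorname{str}\big((\ad z)^{2m}\big)$, so that
\begin{equation}\label{Eq:Wm}
W_m|_\h=2\sum_i(2\epsilon_i)^{2m}-2\sum_{\pm,\pm}(\epsilon_1\pm\epsilon_2\pm\epsilon_3)^{2m} \ \ .
\end{equation}
Put $y_i=\epsilon_i^2$ and $\Sa=\Q[y_1,y_2,y_3]^{S_3}$. We also regard $y_i$ as an invariant quadratic function on the $i$-th summand of $\g_0$. Let
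$$
P=\prod_{\pm,\pm}(\epsilon_1\pm\epsilon_2\pm\epsilon_3)=\sum_iy_i^2-2\sum_{i<j}y_iy_j\in\Sa \ \ .
$$
An element of $\Sa$ which vanishes on the plane $\Pi=\{\epsilon_1+\epsilon_2+\epsilon_3=0\}$ is divisible by $P$, because it is even in each $\epsilon_i$. This applies to \eqref{Eq:Wm}, so $W_m|_\h=Ph_m$ with $h_m\in\Sa$. One finds $h_1=0$ and $h_2=24$.

\section{Cutting connected diagrams}\label{Sec:Cutting}

In this section we show that a connected diagram with at least three legs can be built from trees and horizontal chords with a single cobracket. We then specialise to three legs.

\begin{definition}
Let $H_\ell(n)\subset F_\ell(n)$ be spanned by the diagrams $TA$, where $T\in F_0(n)$ is a tree and $A$ is a word of length $\ell$ in the chords $\Omega_{ij}$. For $\ell\geq 1$ let
$$
C_\ell(n)=\sum_{i<j}F_{\ell-1}(n)\,\Omega_{ij}\subset F_\ell(n) \ \ .
$$
\end{definition}

Both spaces are stable under permutations of the legs. By \eqref{Eq:R2} and \eqref{Eq:R1} we have
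\begin{equation}\label{Eq:Hstable}
H_\ell(n)\,\mu\subset H_\ell(n+1) \ , \qquad H_\ell(n)\,\delta\mu\subset H_{\ell+1}(n) \ \ .
\end{equation}

\subsection{Moving the cobracket}

\begin{lemma}\label{Lem:open}
For $\ell\geq1$ and every leg $i$ we have $F_\ell(n)=F_{\ell-1}(n+1)\,\delta_i$. Moreover, $F_\ell(n)\,\mu\subset C_\ell(n+1)$.
\end{lemma}

\begin{proof}
Choose a shortest path from the leg $i$ to a vertex $v$ lying on a cycle. If it has more than one edge, then the IHX relation at its last edge gives two diagrams in which the leg is closer to a cycle. So we may assume that the leg is attached to $v$. Removing $v$ then leaves a connected diagram, which proves the first claim. The second follows by applying the first to the leg at which $\mu$ is attached and using \eqref{Eq:R1}.
\end{proof}

\begin{lemma}\label{Lem:swap}
Let $n\geq3$, $\ell\geq1$ and $D\in H_{\ell-1}(n+1)\,\delta_i$. Then $D(1+\pi_{ij})\in C_\ell(n)$ for every leg $j\neq i$.
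\end{lemma}

\begin{proof}
Let $D=TA\delta_i$. Since $C_\ell(n)$ is stable under $\pi_{ij}$, we may change $D$ by elements of $C_\ell(n)$. \par
Suppose first that some chord in $A$ has an end on $j$. Using \eqref{Eq:R3} we move the rightmost such chord to the right, and write $A$ as a combination of words $A'\Omega_{jk}$. If $k\notin\{0,i\}$, then $\Omega_{jk}$ commutes with $\delta_i$ and the corresponding term lies in $C_\ell(n)$. The case $k=i$ reduces to $k=0$ by the antisymmetry of $\delta$. So we may assume $D=D'\,\Omega_{0j}\delta_i$ with $D'$ connected. Up to sign, the operator $\Omega_{0j}\delta_i$ is the tree
$$
u(a_i;b_1,b_2,b_3;a_j)=\la[b_3,[b_2,[b_1,a_i]]],a_j\ra \ \ ,
$$
whose legs $b_1,b_2,b_3$ are glued to $D'$. We have
$$
u(a_i;b_1,b_2,b_3;a_j)+u(a_j;b_1,b_2,b_3;a_i)=u(a_i;b_1,b_2,b_3;a_j)-u(a_i;b_3,b_2,b_1;a_j) \ \ .
$$
By IHX, exchanging two neighbouring $b$'s changes $u$ by a tree in which the path from $a_i$ to $a_j$ has only two vertices, carrying $[b_p,b_q]$ and $b_r$. Such a tree is of the form $\pm\pi\delta\,\Omega_{ij}$ for a permutation $\pi$. As $D'\pi\delta$ is connected, we get $D(1+\pi_{ij})\in C_\ell(n)$. \par
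Now suppose that no chord in $A$ has an end on $j$. Let $\rho_b$ be the bracket which replaces the pair $a_j,a_b$ by $[a_j,a_b]$ in position $b$. Sliding the leg $j$ along $T$ by IHX, we write $T$ as a sum of trees $\pm T_0\rho_b$, where $T_0$ is $T$ with the leg $j$ erased. The operator $\rho_b$ commutes with the chords of $A$ which have no end on $b$, and the Jacobi identity gives
$$
\rho_b\,\Omega_{bc}=\Omega_{bc}\,\rho_b+\rho_c\,\Omega_{jb} \ \ .
$$
Hence $T_0\rho_bA\delta_i$ is the sum of $T_0A\rho_b\delta_i$ and of terms $(T_0A_1\rho_c)\,\Omega_{jb}A_2\delta_i$. By \eqref{Eq:Hstable} the latter are covered by the first case. If $b\notin\{0,i\}$, then $T_0A\rho_b\delta_i=(T_0A\delta_i)\rho_b$ lies in $C_\ell(n)$ by Lemma \ref{Lem:open}. If $b\in\{0,i\}$, then $\rho_b\delta_i$ is $\pm\Omega_{ij}$ up to the order of its two outputs. Since $T_0A$ is connected, this term lies in $C_\ell(n)$ as well.
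\end{proof}

\begin{theorem}\label{Thm:cut}
For $n\geq3$, $\ell\geq1$ and every leg $i$ we have
$$
F_\ell(n)=H_{\ell-1}(n+1)\,\delta_i \ \ .
$$
\end{theorem}

\begin{proof}
We use induction on $\ell$, for all $n\geq 3$ at once. The case $\ell=1$ is Lemma \ref{Lem:open}, so let $\ell\geq2$. \par
We first claim that
\begin{equation}\label{Eq:Hsgn}
F_k(m)=H_k(m)+F_k(m)^{\sgn} \qquad\text{for } m\geq4 \text{ and } 0\leq k<\ell \ \ .
\end{equation}
This is clear for $k=0$. For $k\geq1$, the induction hypothesis and Lemma \ref{Lem:swap} show that all transpositions act by $-1$ on $F_k(m)/C_k(m)$. Thus $F_k(m)=C_k(m)+F_k(m)^{\sgn}$. By induction on $k$ it remains to show that $U\Omega_{pq}\in H_k(m)$ for $U\in F_{k-1}(m)^{\sgn}$. By \eqref{Eq:R1},
$$
U\Omega_{pq}=\tfrac12\,U(1-\pi_{pq})\Omega_{pq}=\tfrac12\,(U\delta)\mu \ \ .
$$
We apply the induction hypothesis to $U\delta\in F_k(m-1)$ and to the leg at which $\mu$ is attached. This gives $U\Omega_{pq}\in H_{k-1}(m)\,\delta\mu\subset H_k(m)$, and \eqref{Eq:Hsgn} follows. \par
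Next let $M=\sum_jH_{\ell-1}(n+1)\,\delta_j$, which is stable under permutations. By Lemma \ref{Lem:open} and \eqref{Eq:Hsgn}, for any fixed $j$ the quotient $F_\ell(n)/M$ is spanned by the elements $U\delta_j$ with $U$ antisymmetric. So every transposition which fixes $j$ acts by $-1$ on this quotient. As $n\geq3$, every transposition fixes some leg. Therefore $U\delta_1$ is congruent modulo $M$ to its antisymmetrisation
$$
\frac1n\sum_{j=1}^nU(e,a_1,\dots,[a_j,e],\dots,a_n) \ \ .
$$
This sum vanishes by \eqref{Eq:inv}, because the one missing term contains $[e,e]=0$. Hence $F_\ell(n)=M$. \par
Finally, let $D\in H_{\ell-1}(n+1)\,\delta_j$ with $j\neq i$. Then $D\pi_{ij}\in H_{\ell-1}(n+1)\,\delta_i$, and $D+D\pi_{ij}\in C_\ell(n)$ by Lemma \ref{Lem:swap}. The induction hypothesis and \eqref{Eq:R2} give
$$
C_\ell(n)=\sum_{p<q}H_{\ell-2}(n+1)\,\delta_i\,\Omega_{pq}\subset H_{\ell-1}(n+1)\,\delta_i \ \ .
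$$
So $D\in H_{\ell-1}(n+1)\,\delta_i$, as required.
\end{proof}

\subsection{Diagrams with three legs}

\begin{theorem}\label{Thm:Lambda}
We have $F(3)=\Lambda=\Lambda'$ and $F(0)=\Lambda\Theta$.
\end{theorem}

\begin{proof}
We show $F_\ell(3)=\Lambda'_\ell$ by induction on $\ell$. By IHX, a diagram with one cycle is a combination of diagrams whose legs are all attached to the cycle. This settles $\ell=1$, and $\ell=0$ is trivial. Let $\ell\geq2$ and $K=\Lambda'_{>0}F(4)$, and write $\equiv$ for congruence modulo $K$. \par
Let $1\leq m\leq\ell-1$ and $Y\in F_{m-1}(4)$. Then $Y\delta\in F_m(3)=\Lambda'_m$, so $Y\delta\mu\in K$, and \eqref{Eq:R1} gives
\begin{equation}\label{Eq:K1}
Y\Omega_{ij}\pi_{ij}\equiv Y\Omega_{ij} \ \ .
\end{equation}
By \eqref{Eq:inv}, the sum $\sum_{j\neq i}Y\Omega_{ij}$ is, up to sign, the diagram $Y$ with a bubble on the leg $i$. It is therefore a multiple of $t$. Combining these four relations we get
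\begin{equation}\label{Eq:K2}
Y(\Omega_{12}+\Omega_{13}+\Omega_{14})\equiv0 \ , \qquad Y\Omega_{ij}\equiv Y\Omega_{kl} \quad\text{for } \{i,j,k,l\}=\{1,2,3,4\} \ \ .
\end{equation}
Consider the ladders $L_m=\la\Omega^{m+1}(a_1\otimes a_2),a_3\otimes a_4\ra\in F_m(4)$. They satisfy $L_m=L_{m-1}\Omega_{12}$, so $L_m\pi_{12}\equiv L_m$ for $1\leq m\leq\ell-1$. \par
We claim that in this range $H_m(4)$ is contained in the span $V_m$ of $K$ and the permutations of $L_m$. For $m=1$ this holds because $L_1$ is a square. For $m\geq2$, by induction and \eqref{Eq:K2} it suffices to treat $X=L_{m-1}\Omega_{13}$. We have $X\pi_{13}\equiv X$ by \eqref{Eq:K1}, and
$$
X\pi_{12}\equiv L_{m-1}\Omega_{23}\equiv L_{m-1}\Omega_{14}\equiv-X-L_m \ \ .
$$
So modulo $V_m$ the element $X$ is fixed by $\pi_{13}$ and negated by $\pi_{12}$. Since $(\pi_{12}\pi_{13})^3=1$, it lies in $V_m$. \par
By Theorem \ref{Thm:cut} we have $F_\ell(3)=H_{\ell-1}(4)\,\delta$. The elements of $K$ contribute elements of $\Lambda'$, by induction. It remains to join two legs of $L_{\ell-1}$ in a new vertex. The pairs $\{1,2\}$ and $\{3,4\}$ produce a triangle, hence an element of $tF_{\ell-1}(3)\subset\Lambda'$. The pairs $\{1,3\}$ and $\{2,4\}$ close one side of the ladder to an $(\ell+1)$-gon and produce $\pm x_\ell$. The other two pairs reduce to these because $L_{\ell-1}\pi_{12}\equiv L_{\ell-1}$. This proves the first statement. \par
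A non-zero connected trivalent graph has no bridge. Removing one of its vertices therefore gives an element of $F(3)=\Lambda$, which proves the second statement.
\end{proof}

In particular, every non-empty trivalent graph has weight zero for the superalgebra $\g$ of Section \ref{Sec:D21}.

\section{Polywheels in graph homology}\label{Sec:Polywheels}

Let $w=w_{2m_1}\cdots w_{2m_r}$. We delete one trivalent vertex of the first wheel, which creates three labelled legs, and sum over all pairings of the unlabelled legs. Let $\lambda_w\in F_{|w|-1}(3)=\Lambda_{|w|-1}$ be the connected part of the result. Each of the other terms has a component with at most one leg, and so has weight zero. Since graphs with a bridge vanish, we have
$$
\la w\ra_c=\pm\lambda_w\Theta \ \ .
$$
In this section we compute $\chi_s(\lambda_w)$ and deduce that the $\lambda_w$ span $\Lambda/t\Lambda$.

\subsection{Invariant integration}

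Fix a basis $\xi_1,\dots,\xi_8$ of $\g_1$, and let $\theta\in\Oa$ be the product of the dual odd coordinates. It is invariant under $\g_0$. For a finite dimensional $\g$-module $M$, let $\operatorname{pr}\colon M\to M^{\g_0}$ be the $\g_0$-equivariant projection. The next lemma is standard \cite{Go,SZ}, and we include the short proof.

\begin{lemma}\label{Lem:N}
There is an element $v\in U(\g)$, equal to $\xi_1\cdots\xi_8$ plus a combination of shorter products of the $\xi_i$, such that the natural operator $N=v\circ\operatorname{pr}$ maps every $M$ into $M^\g$. There is a constant $c\neq0$ such that $B(m,Nm')=c\,B(Nm,m')$ for every even invariant pairing $B$ of finite dimensional modules.
\end{lemma}

\begin{proof}
For a finite dimensional $\g_0$-module $V$, the induced module $\Ind V$ is isomorphic to the coinduced module, because $\bigwedge^8\g_1$ is trivial \cite{BF}. Hence $(\Ind V)^\g\cong V^{\g_0}$. Let $v\otimes1$ span $(\Ind\C)^\g$. Its leading term for the PBW filtration is annihilated by left multiplication with $\g_1$ in $\bigwedge\g_1$, so we can normalise it to be $\xi_1\cdots\xi_8$. \par
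We have $M\cong\bigoplus_VV\otimes\operatorname{Hom}_\g(\Ind V,M)$, where $V$ runs over the simple $\g_0$-modules. By the Yoneda lemma, the natural linear maps $M\to M^\g$ form the space $\prod_VV^*\otimes(\Ind V)^\g$, which is the line spanned by $N$. Precomposition makes this line a $\g$-module, which is trivial since $\g$ is simple. So $N$ annihilates $\g M$. The transpose of $N$ is therefore a non-zero natural map with values in the invariants, and hence a non-zero multiple of $N$.
\end{proof}

We apply $N$ to $\Oa$ degree by degree. In what follows, $c_1$ and $c_2$ are non-zero constants which only depend on $s$ and the chosen basis.

\begin{lemma}\label{Lem:norm}
An invariant $\phi\in\Oa$ is determined by $\phi|_\h$. If $\phi|_\h=P^2G$ with $G\in\Sa$, then $\phi=c_1N(\theta G)$.
\end{lemma}

\begin{proof}
Grade $\Oa$ by the degree in the odd coordinates. An element $\xi\in\g_1$ acts as the sum of an operator raising this degree by one and the operator $\pm\partial_{[\xi,z]}$ lowering it by one, where $z\in\g_0$ is the even variable. Moreover, $\det(\ad z|_{\g_1})=P(z)^2$. \par
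If $\phi|_\h=0$, then $\phi|_{\g_0}=0$ by $\g_0$-invariance. The lowest component of $\phi$ is annihilated by all $\partial_{[\xi,z]}$. Since $P\neq0$, it is annihilated by all odd derivatives, and so $\phi=0$. \par
Only the term $\xi_1\cdots\xi_8$ of $v$ contributes to $N(\theta G)|_{\g_0}$, and it does so through the eight lowering operators. So $N(\theta G)|_{\g_0}=\pm P^2G$, and the second claim follows from the first.
\end{proof}

Let $\Delta$, $\Delta_0$ and $\Delta_\h$ be the Laplacians of the invariant form on $\g$, $\g_0$ and $\h$. We define the Gaussian integrals of polynomials on $\g$ and $\g_0$ by
$$
E(\phi)=(e^{\Delta/2}\phi)(0) \ , \qquad E_0(\phi)=(e^{\Delta_0/2}\phi)(0) \ \ .
$$
The functional $E$ is $\g$-invariant. By Wick's formula, applying it to the weight of a diagram amounts to summing over all pairings of the unlabelled legs. As $\g_0$ and $\g_1$ are orthogonal and the form on $\g_1$ is non-degenerate, we have
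\begin{equation}\label{Eq:Berezin}
E(\phi\,\theta)=c_2\,E_0(\phi|_{\g_0}) \ \ .
\end{equation}
Each summand of $\g_0$ has dimension three, so
\begin{equation}\label{Eq:moments}
E_0(y_1^{n_1}y_2^{n_2}y_3^{n_3})=\prod_i(2n_i+1)!!\,s_i^{n_i} \ \ .
\end{equation}
Letting $s$ vary, we regard $E_0$ as a degree preserving linear map $\Sa\to\Q[\sigma,\tau]$. For example, $E_0(P)=-48\sigma$.

\begin{lemma}\label{Lem:f}
The tensor $f\in\g^{\otimes3}$ lies in the image of $N$.
\end{lemma}

\begin{proof}
We use the classical formula for the radial part of the Laplacian \cite{Be}: for an invariant $\phi$,
$$
(\Delta\phi)|_\h=\Big(\Delta_\h+\sum_{\beta\text{ even}}\beta^{-1}\partial_\beta-\sum_{\beta\text{ odd}}\beta^{-1}\partial_\beta\Big)\,\phi|_\h \ \ .
$$
Here the sums run over all roots, and $\partial_\beta$ is the derivative along the vector dual to $\beta$. Put
$$
J=\frac{8\epsilon_1\epsilon_2\epsilon_3}{P}=\sum_{\eta,\eta'=\pm1}\frac{\eta\eta'}{\epsilon_1+\eta\epsilon_2+\eta'\epsilon_3} \ \ .
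$$
The odd roots are isotropic, so $\Delta_\h J=0$ and the radial part equals $J^{-1}\circ\Delta_\h\circ J$. The radial part of $\Delta_0$ is obtained in the same way from $\epsilon_1\epsilon_2\epsilon_3$. Hence $\phi|_\h=PG$ implies $(\Delta\phi)|_\h=P\,\Delta_0G$. Since $W_2|_\h=24P$ and $\Delta_0^2P=8E_0(P)\neq0$, Lemma \ref{Lem:norm} shows that $\Delta^2(W_2^2)$ is a non-zero multiple of $W_2$, and that $W_2^2$ lies in the image of $N$. This image is preserved by all maps of $\g$-modules, so it contains $W_2$. \par
Exchanging two neighbouring legs of a square changes it by a multiple of $t$. By \eqref{Eq:chi}, the weight of the square with labelled legs is therefore symmetric. It is the polarisation of $W_2$, and so lies in the image of $N$. The diagram $x_3$ is obtained by gluing a tree to a square. Thus its weight $\chi_s(x_3)f$ lies in the image of $N$, and $\chi_s(x_3)\neq0$.
\end{proof}

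\subsection{Computation on polywheels}

For $w=w_{2m_1}\cdots w_{2m_r}$ with $r\geq3$ we put
$$
G_w=P^{r-2}h_{m_1}\cdots h_{m_r}\in\Sa \ \ .
$$
This polynomial has degree $|w|-4$ in the $y_i$ and does not depend on $s$.

\begin{proposition}\label{Prop:Gauss}
For every $s$ there is a constant $\kappa_s$ such that $E_0(G_w)=\kappa_s\,\chi_s(\lambda_w)$ for all products $w$ of at least three wheels.
\end{proposition}

\begin{proof}
By Lemma \ref{Lem:f} we can fix an even $u\in\g^{\otimes3}$ with $Nu=f$. The weight of the first wheel with one vertex deleted is a map of $\g$-modules $\Phi\colon\g^{\otimes3}\to\Oa$. We order the three labelled legs so that gluing the vertex back in gives $\Phi(f)=W_{m_1}$. Let $\phi=W_{m_2}\cdots W_{m_r}$. By Wick's formula and the definition of $\lambda_w$,
$$
E(\Phi(u)\,\phi)=\chi_s(\lambda_w)\,f(u) \ \ .
$$
On the other hand, $\phi|_\h=P^2G$ with $G=P^{r-3}h_{m_2}\cdots h_{m_r}$. Lemmas \ref{Lem:norm} and \ref{Lem:N}, the naturality of $N$ and \eqref{Eq:Berezin} give
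$$
E(\Phi(u)\,\phi)=c_1E\big(\Phi(u)\,N(\theta G)\big)=cc_1E\big(\Phi(Nu)\,\theta G\big)=cc_1c_2\,E_0(Ph_{m_1}G) \ \ .
$$
So the claim holds with $\kappa_s=f(u)/(cc_1c_2)$.
\end{proof}

The next two lemmas determine the span of the polynomials $E_0(G_w)$.

\begin{lemma}\label{Lem:span}
The polynomials $G_w$ span the ideal $P\Sa$.
\end{lemma}

\begin{proof}
We will show that the products $h_ah_b$ span $\Sa/P\Sa$. By induction on the degree, $P\Sa$ is then spanned by the elements $P^jh_ah_b$ with $j\geq1$. These are multiples of $G_w$ for $w=w_4^jw_{2a}w_{2b}$. \par
Let $p_i=\epsilon_1^i+\epsilon_2^i+\epsilon_3^i$. Up to sign, the odd roots are $p_1$ and $2\epsilon_i-p_1$. Expanding \eqref{Eq:Wm} and $P$ to first order in $p_1$, we see that for $m\geq2$ the restriction of $h_m$ to $\Pi=\{p_1=0\}$ is a non-zero multiple of $p_{2m-1}/p_3$. For homogeneous $G\in\Sa$, the function $p_3^2G$ on $\Pi$ is symmetric, has even degree $d\geq 6$ in the $\epsilon_i$ and vanishes at $z_0=(1,-1,0)$. So it suffices to show that every such function is a combination of the $p_ip_j$ with $i,j$ odd and $i+j=d$. Dually, let $\varphi$ be an $S_3$-invariant functional on the polynomials of degree $d$ on $\Pi$ which annihilates these products. We have to show that, on symmetric polynomials, $\varphi$ is a multiple of evaluation at $z_0$. \par
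Subtracting a multiple of the symmetrised evaluation, we may assume $\varphi(p_d)=0$. From $p_ip_j=p_d+\sum_{a\neq b}\epsilon_a^i\epsilon_b^j$ we then get $\varphi(\epsilon_1^i\epsilon_2^j)=0$ for all odd $i,j$. Hence the binary form $B(u,v)=\varphi((u\epsilon_1+v\epsilon_2)^d)$ is even in $v$. Exchanging $\epsilon_2$ and $\epsilon_3$ gives
$$
B(u,v)=B(u-v,-v)=B(u-v,v) \ \ ,
$$
so $B$ does not depend on $u$. As $B$ is symmetric in $u$ and $v$, it vanishes, and so does $\varphi$.
\end{proof}

\begin{lemma}\label{Lem:onto}
The space $E_0(P\Sa)$ contains all homogeneous elements of $\Q[\sigma,\tau]$ of degree $d\geq2$ in $s$.
\end{lemma}

\begin{proof}
Let $n=(n_1,n_2,n_3)$ and $b_i=2n_i+3$. By \eqref{Eq:moments},
$$
E_0(Py^n)=E_0(y^n)\Big(\sum_ib_i(b_i+2)s_i^2-2\sum_{i<j}b_ib_js_is_j\Big) \ \ .
$$
Substituting $s_1^2=-s_1s_2-s_1s_3$ and its permutations, we find that this is a non-zero multiple of
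$$
q_n=s^n\sum_{i<j}c_{ij}s_is_j \ , \qquad c_{ij}=(n_i+n_j+3)(n_i+n_j+4) \ \ .
$$
So the average $\overline{q}_n$ of $q_n$ over $S_3$ lies in $E_0(P\Sa)$. \par
The monomials $\sigma^a\tau^j$ with $2a+3j=d$ form a basis in degree $d$, and $\sigma^a\tau^j$ vanishes to order exactly $j$ along $s_1=0$. It suffices to find, for each such pair $(a,j)$, an element $\overline{q}_n$ of degree $d$ with this order of vanishing.
\begin{itemize}
\item For $a\geq2$ take $n=(j,j+a-1,j+a-1)$. Then $\overline{q}_n$ is congruent to $\frac13c_{23}\,s_1^j(s_2s_3)^{j+a}$ modulo $s_1^{j+1}$.
\item For $a=1$ take $n=(j,j,j)$. Then $\overline{q}_n=c_{12}\,\sigma\tau^j$.
\item For $a=0$ take $n=(j-1,j-1,j)$. Then $q_n=\tau^{j-1}(c_{12}\tau-c_{13}s_3^3)$. The average of $s_3^3$ is $\tau$, so $\overline{q}_n=(c_{12}-c_{13})\tau^j=-4(j+1)\tau^j$. \qedhere
\end{itemize}
\end{proof}

\subsection{The spanning theorem}

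\begin{theorem}\label{Thm:main}
The connected polywheels span $F(0)$. Hence the polywheels generate the algebra $\Aa$.
\end{theorem}

\begin{proof}
We use induction on the degree $k$, the case $k=1$ being clear. By \eqref{Eq:w2} and Theorem \ref{Thm:Lambda}, it suffices to show for $k\geq2$ that the connected polywheels span $\Lambda_{k-1}\Theta$ modulo multiples of $t$. By Theorems \ref{Thm:Lambda} and \ref{Thm:Kneissler},
\begin{equation}\label{Eq:upper}
\dim(\Lambda/t\Lambda)_{k-1}\leq\dim\Q[\sigma,\tau]_{k-4} \ \ .
\end{equation}
The right hand side vanishes for $k=2,3,5$. \par
For $k=4$ the quotient is spanned by $x_3$, and $x_3\Theta$ is the cube up to sign. Consider $\la w_4^2\ra_c$. A pairing which joins two legs of the same wheel produces a bubble or a triangle, and hence a multiple of $t$. Since the square is symmetric in its legs modulo $t$, the other $24$ terms agree modulo $t$. So $\la w_4^2\ra_c$ is congruent to $\pm24\,x_3\Theta$. \par
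Let $k\geq6$, and let $w$ run over the products of at least three wheels with $|w|=k$. Suppose that $\sum_wr_w\lambda_w\in t\Lambda$ for some $r_w\in\Q$. By \eqref{Eq:chi} and Proposition \ref{Prop:Gauss}, the polynomial $\sum_wr_wE_0(G_w)$ vanishes at every $s$ with $\sigma\tau\neq0$, and so it is zero. Hence the span of the $\lambda_w$ in $(\Lambda/t\Lambda)_{k-1}$ maps onto the span of the $E_0(G_w)$. The latter is $\Q[\sigma,\tau]_{k-4}$ by Lemmas \ref{Lem:span} and \ref{Lem:onto}. Comparing with \eqref{Eq:upper}, we see that the $\lambda_w$ span $(\Lambda/t\Lambda)_{k-1}$.
\end{proof}

\section{Applications}\label{Sec:Applications}

In this section we apply Theorem \ref{Thm:main} to hyperk\"ahler manifolds and to homology spheres. For $\Gamma\in\Aa$ of degree $n$ we fix a rational polynomial $Q_\Gamma$ with
\begin{equation}\label{Eq:Q}
\Gamma=Q_\Gamma\big((\la w\ra)_w\big) \ \ .
\end{equation}
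Its variables are indexed by the products of wheels $w$ with $1\leq|w|\leq n$. We choose it homogeneous of degree $n$, where the variable indexed by $w$ has degree $|w|$.

\subsection{Hyperk\"ahler manifolds}

Let $X$ be an irreducible compact hyperk\"ahler manifold of complex dimension $2n$ with holomorphic symplectic form $\omega$. For $w=w_{2m_1}\cdots w_{2m_r}$ with $|w|\leq n$ and $\alpha\in H^2(X,\C)$ we put
$$
I_w(\alpha)=\int_Xe^{\alpha}\prod_{i=1}^r\big(-(2m_i)!\,\ch_{2m_i}(X)\big) \ , \qquad I(\alpha)=\int_Xe^\alpha \ \ .
$$
We recall two facts.
\begin{itemize}
\item The Rozansky--Witten construction is a ring homomorphism $\RW\colon\Aa\to H^*(X,\Oa_X)$ which sends degree $k$ to degree $2k$. In the normalisation of \cite{NW} it satisfies
\begin{equation}\label{Eq:RWwheel}
\int_X\RW(\la w\ra)\,e^{\omega+\overline\omega}=I_w(\omega+\overline\omega) \ \ ,
\end{equation}
see \cite{Ka,HS,NW}. For $\Gamma$ of degree $n$, the Rozansky--Witten invariant is $b_\Gamma(X)=\int_X\RW(\Gamma)\,e^{\omega+\overline\omega}$. Other normalisations differ by a factor which only depends on $n$.
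\item Let $q$ be the Beauville--Bogomolov form. The Fujiki relations state that $I(\alpha)=C\,q(\alpha)^n$ and $I_w(\alpha)=C_w\,q(\alpha)^{n-|w|}$, with constants $C\neq0$ and $C_w$ which do not depend on $\alpha$, see \cite{Fu,Hu}.
\end{itemize}

\begin{theorem}\label{Thm:RW}
For every $\Gamma\in\Aa$ of degree $n$ and every $\alpha\in H^2(X,\C)$ with $\alpha^{2n}\neq0$ we have
$$
b_\Gamma(X)=n!\,I(\alpha)\;Q_\Gamma\left(\Big(\frac{(n-|w|)!}{n!}\,\frac{I_w(\alpha)}{I(\alpha)}\Big)_w\right) \ \ .
$$
\end{theorem}

\begin{proof}
By the Fujiki relations and the homogeneity of $Q_\Gamma$, the right hand side does not depend on $\alpha$. So we may take $\alpha=\omega+\overline\omega$, for which $I(\alpha)=(n!)^{-2}\int_X\omega^n\overline\omega^n$. \par
Since $X$ is irreducible, $H^*(X,\Oa_X)=\C[\overline\omega]/(\overline\omega^{n+1})$. For $\gamma\in\Aa$ of degree $k\leq n$ we can therefore write $\RW(\gamma)=\beta_\gamma\overline\omega^k$ with $\beta_\gamma\in\C$, and then
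$$
\int_X\RW(\gamma)\,e^{\alpha}=\frac{n!}{(n-k)!}\,I(\alpha)\,\beta_\gamma \ \ .
$$
For $\gamma=\la w\ra$, Equation \eqref{Eq:RWwheel} shows that the arguments of $Q_\Gamma$ in the statement are the numbers $\beta_{\la w\ra}$. For $\gamma=\Gamma$ we get $b_\Gamma(X)=n!\,I(\alpha)\beta_\Gamma$. Applying $\RW$ to \eqref{Eq:Q} gives $\beta_\Gamma=Q_\Gamma((\beta_{\la w\ra})_w)$.
\end{proof}

\begin{corollary}\label{Cor:top}
The Rozansky--Witten invariants of $X$ are rational numbers determined by its rational cohomology ring, its fundamental class and its rational Pontryagin classes. Homeomorphic irreducible compact hyperk\"ahler manifolds have the same Rozansky--Witten invariants.
\end{corollary}

\begin{proof}
The classes $\ch_{2m}(X)$ are universal rational polynomials in the Pontryagin classes, and $\alpha$ can be chosen rational. This gives the first claim. A homeomorphism preserves the rational Pontryagin classes by Novikov's theorem \cite{No}. It then also preserves the orientation, because both manifolds have $\widehat{A}$-genus $n+1\neq0$.
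\end{proof}

\begin{remark}
The identity \eqref{Eq:Q} holds in graph homology. So on any holomorphic symplectic manifold, irreducible or not, every Rozansky--Witten class of a trivalent graph is a universal polynomial in the classes $\RW(\la w\ra)$. These are contractions of products of Chern characters with powers of $\omega^{-1}$.
\end{remark}

\subsection{Seifert fibred homology spheres}

Let $Z(M)$ be the LMO invariant \cite{LMO} of an integral homology sphere $M$. It is multiplicative under connected sum, and $\log Z(M)$ lies in the degree completion of $F(0)$. Every rational finite type invariant is a linear function of a truncation of $Z$ \cite{Le}. \par
Let $M$ be a Seifert fibred homology sphere whose exceptional fibres have the pairwise coprime orders $d_1,\dots,d_r$, and put $d=d_1\cdots d_r$. Define the non-zero rational numbers $B'_m$ by $\sum_{m\geq1}B'_mz^{2m}=\frac12\log\frac{\sinh(z/2)}{z/2}$. For one of the two orientations of $M$, the formula of Bar-Natan and Lawrence \cite[Section 5]{BL} can be written as
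\begin{equation}\label{Eq:BL}
\log Z(M)=Z_0+c(M)\,\Theta+\Big\la\exp\Big(\sum_{m\geq1}B'_m\,d^m\,u_m\,w_{2m}\Big)\Big\ra_c \ , \qquad u_m=2-r+\sum_{i=1}^rd_i^{-2m} \ \ .
\end{equation}
Here $Z_0$ does not depend on $M$. The number $c(M)$ is the sum of a bounded term and a fixed multiple of a sum of $r$ Dedekind sums with denominators $d_i$. In particular, $c(M)=O(d_1+\dots+d_r)$.

\begin{theorem}\label{Thm:Seifert}
For every $k$, the truncations of $\log Z(M)$ for Seifert fibred homology spheres $M$ span the part of $F(0)$ of degree at most $k$. A rational finite type invariant of integral homology spheres which is additive under connected sum and vanishes on all Seifert fibred homology spheres is zero.
\end{theorem}

\begin{proof}
Let $\varphi\neq0$ be a functional on $F(0)$ which vanishes in high degrees and annihilates all elements \eqref{Eq:BL}. Let $k$ be the largest degree in which it is non-zero. The degree one part of $Z$ is a non-zero multiple of the Casson invariant, which does not vanish on the Poincar\'e sphere. So $k\geq2$. Let $R(u_1,\dots,u_k)$ be the value of $\varphi$ on the degree $k$ part of $\la\exp(\sum_mB'_mu_mw_{2m})\ra_c$. The coefficients of this polynomial are non-zero multiples of the numbers $\varphi(\la w\ra_c)$ with $|w|=k$. Hence $R\neq0$ by Theorem \ref{Thm:main}. \par
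Take $r=k+1$, fix distinct primes $d_1,\dots,d_k$, and let $d_{k+1}$ tend to infinity through the primes. Dividing the equation $\varphi(\log Z(M))=0$ by $d^k$ and passing to the limit, we find that $R$ vanishes at the point $u_m=1-k+\sum_{i\leq k}d_i^{-2m}$. The first $k$ power sums of $k$ variables are algebraically independent, so these points are Zariski dense. This contradicts $R\neq0$ and proves the first claim. \par
A finite type invariant is a polynomial in a truncation of $\log Z$. If it is additive, then evaluating on connected sums of copies of a fixed manifold shows that it agrees with the linear part of this polynomial. So the second claim follows from the first.
\end{proof}

\end{document}
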